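\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\cc{{\mathfrak c}}
\def\proof{\par\noindent Proof\par\noindent}
\def\qed{\par\noindent QED\par}
\def\om{\omega}
\def\al{\alpha}
\def\sig{\sigma}
\def\eps{\varepsilon}
\def\diag{\Delta}
\def\sq{\subseteq}
\def\sm{\setminus}
\def\res{{\upharpoonright}}
\def\cat{{}^\frown}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\begin{center}
{On squares of Radon spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
Abstract: We construct in ZFC a compact Radon space whose square is not
Radon. This settles the product problem of Schwartz, for which Wage had
found a counterexample under the continuum hypothesis. The main lemma
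combines a tower, whose order is an $F_\sig$ set of pairs, with a
concentration property obtained by diagonalizing against Borel sets.
We also prove that the square is the only obstruction: if $X^2$ is Radon,
then so are $X^\om$ and the product of $X$ with any Radon space. Finally,
continuous images of compact Radon spaces are Radon.
\end{quote}

All spaces here are Hausdorff and all measures are finite and nonnegative.
A space is \emph{Radon} if every Borel measure on it is inner regular with
respect to compact sets. The following problem goes back to Schwartz
\cite{schwartz}.

\bigskip
Question. Is the product of two Radon spaces a Radon space? Is this so at
least for compact spaces?

\bigskip
Wage \cite{wage} gave a compact counterexample under the continuum
hypothesis. There is also a counterexample if some probability measure on
all subsets of $2^\om$ vanishes on points, since the square of the split
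interval then fails to be Radon. See Fremlin \cite[\S\S434, 438]{fremlin}
and Bogachev \cite[\S7.14]{bog} for accounts of the subject. To my knowledge
every earlier counterexample needs a hypothesis beyond ZFC.

\begin{theorem}\label{main}
(ZFC) There is a separable, first countable, zero-dimensional compact
Radon space $K$ such that $K^2$ is not Radon.
\end{theorem}

We borrow a tower from Miller \cite{miller}. To make a space and its square
behave differently, he modifies the topology on a set of reals built from
a tower. He plays two facts against each other: the pairs from the tower
satisfy an $F_\sig$ relation, and a diagonalization against all Borel sets
yields a concentration property. For us the $F_\sig$ relation will make $K$
Radon, and concentration will put a bad measure on $K^2$. Miller gets both
facts from one recursion of length $\om_1$, using CH. We use a tower of
length $\om_1$ as a universally null set and diagonalize in $\cc$ steps, in the manner of van Douwen's
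ZFC version \cite{vd} of the Kunen line \cite{jkr}. The new step is to link
the two by writing members of the tower into the shapes of the
neighborhoods in $K$.

Let $\lambda$ be the coin-tossing measure on $2^\om$ and $<$ the
lexicographic order. For a finite binary sequence $s$, let $[s]$ be the set
of its extensions in $2^\om$. A bar denotes closure in the usual topology
of $2^\om$.

\begin{lemma}\label{key}
There are a set $Y=\{y_\al:\al<\om_1\}$ of distinct points of $2^\om$, a
rank function $\rho:2^\om\to\om_1$, and, for each $z$ with $\rho(z)>0$,
integers $n_1(z)<n_2(z)<\cdots$ and points $w_1(z),w_2(z),\ldots$ with the
following properties.
\begin{enumerate}
\item Every Borel measure on $Y$ is carried by a countable set.

\item $z(n_k(z))=0$, $\rho(w_k(z))<\rho(z)$, and $w_k(z)$ belongs to
$$H_k(z)=[\,(z\res n_k(z))\cat 1\cat (y_{\rho(z)}\res k)\,].$$

\item Let $D_j$, $j<\om$, be countable subsets of $2^\om$ and let $B$ be a
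Borel set with $\lambda(B)>0$. Then there is $z\in B$ with $\rho(z)>0$ such
that, whenever $z\in\overline{D_j}$, we have $w_k(z)\in D_j$ for infinitely
many $k$.
\end{enumerate}
\end{lemma}

Item 3 is the concentration property. It says that a Borel set containing
all the points which serve a given sequence $(D_j)$ contains almost every
point.

\medskip
\proof
View points of $2^\om$ as subsets of $\om$, and write $u\sq^*v$ when
$u\sm v$ is finite. Choose infinite sets $y_\al$, $\al<\om_1$, such that
$\al<\beta$ implies $y_\beta\sq^*y_\al$ and $y_\al\not\sq^*y_\beta$. The set
$$R=\{(u,v):u\sq^*v\}$$
is $F_\sig$, and $Y^2\sq R\cup R^{-1}$. Let $m$ be a Borel measure on $Y$
which vanishes on points. Each section $\{v\in Y:y_\al\sq^*v\}$ is
countable. By Fubini's theorem $R\cap Y^2$ and $R^{-1}\cap Y^2$ are null
for $m\times m$, so $m=0$. Removing the point masses from an arbitrary
measure, we get item 1. (This is a classical way to obtain a universally
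null set.)

For item 3 we may assume that $D_0$ is dense in $2^\om$. List in order type
$\cc$ all pairs consisting of such a sequence $(D_j)$ and a Borel set $B$
of positive measure. At each stage we assign ranks to countably many
points, so fewer than $\cc$ points have been ranked before any given stage.

At the stage devoted to $(D_j)$ and $B$, first give rank $0$ to the unranked
points of $\bigcup_jD_j$. Take $\al<\om_1$ above the ranks of all points of
$\bigcup_jD_j$. By the Lebesgue density theorem, almost every $z\in B$ has
infinitely many zeros and satisfies
$$\lim_n\frac{\lambda(\overline{D_j}\cap[z\res n])}{\lambda([z\res n])}=1
\quad\mbox{ for all $j$ with } z\in\overline{D_j}.$$
There are $\cc$ such points. Choose one which is unranked, and put
$\rho(z)=\al$.

Let $j_1,j_2,\ldots$ list the nonempty set $\{j:z\in\overline{D_j}\}$, each
member infinitely often. For fixed $k$ the open set
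$[(z\res n)\cat1\cat(y_\al\res k)]$ has relative measure $2^{-k-1}$ in
$[z\res n]$. For all large $n$ it therefore meets $\overline{D_{j_k}}$, and
hence $D_{j_k}$. So we can choose increasing $n_k(z)$ with $z(n_k(z))=0$,
and points $w_k(z)\in H_k(z)\cap D_{j_k}$.

When the recursion is over, give rank $0$ to all remaining points.
\qed

\bigskip
The definition of $K$ depends on which of two cases holds.

\medskip\noindent
Case A. No probability measure on all subsets of $2^\om$ vanishes on points.
We take $\rho$, $w_k(z)$ and $H_k(z)$ from Lemma \ref{key}.

\medskip\noindent
Case B. There is such a measure. We let $\rho$ be identically $0$. This
gives the known example, in the form of the split Cantor set.

\medskip
Call the sets $H_k(z)$ the \emph{holes} of $z$. A point of rank $0$ has no
holes, and for such a point the unions over $k$ below are empty. The holes
of $z$ are pairwise disjoint clopen sets which lie to the right of $z$ and
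converge to $z$. Hence
$$O_z=\{t:t>z\}\sm\bigcup_kH_k(z)$$
is open in $2^\om$.

Let $K$ consist of two copies $z^-,z^+$ of each $z\in2^\om$. For
$V\sq2^\om$ put $V^*=\{z^-,z^+:z\in V\}$. By recursion on $\rho(z)$ define
$A_z\sq K$ and $W_z\sq2^\om$ by
\begin{align*}
A_z&=\{z^+\}\cup O_z^*\cup\bigcup_k\bigl(A_{w_k(z)}\cap H_k(z)^*\bigr),\\
W_z&=\{z\}\cup\bigcup_k\bigl(W_{w_k(z)}\cap H_k(z)\bigr).
\end{align*}
Thus $z^+\in A_z$ and $z^-\notin A_z$. By induction, $W_z$ is countable and
all its points other than $z$ have rank less than $\rho(z)$. Give $K$ the
topology generated by the sets $V^*$ with $V$ clopen, the sets $A_z$, and
their complements. From now on $V$ and $V'$ denote clopen subsets of $2^\om$.

For all $z,t\in2^\om$ there is $V\ni t$ such that
\begin{equation}\label{local}
\begin{array}{ll}
A_z\cap V^*=A_t\cap V^* &\mbox{ if } t\in W_z,\\[2pt]
A_z\cap V^*\mbox{ is }\emptyset\mbox{ or }V^* &\mbox{ if } t\notin W_z.
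\end{array}
\end{equation}
This is clear if $t\leq z$ or $t\in O_z$. Otherwise $t$ lies in a hole
$H_k(z)$. Over that hole $A_z$ and $W_z$ agree with $A_{w_k(z)}$ and
$W_{w_k(z)}$, so induction on the rank applies.

By (\ref{local}), as $V$ ranges over the clopen neighborhoods of $t$, the
sets $V^*\cap A_t$ form a base at $t^+$ and the sets $V^*\sm A_t$ form a
base at $t^-$. So $K$ is Hausdorff, zero-dimensional and first countable.
An ultrafilter on $K$ projects to an ultrafilter converging to some
$t\in2^\om$. It then converges to $t^+$ if it contains $A_t$, and to $t^-$
if it does not. So $K$ is compact. Let $Q$ be the set of eventually constant
sequences. Every $z\notin Q$ is in the closure of both of the open sets
$\{t:t<z\}$ and $O_z$, so the countable set $Q^*$ is dense in $K$.

Say that a Borel measure on a space is \emph{locally null} if every point
has an open neighborhood of measure zero. We use the following standard
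criterion, which is proved in the appendix.

\begin{prop}\label{crit}
A compact space is Radon iff none of its subspaces carries a nonzero
locally null Borel measure.
\end{prop}

\bigskip\noindent
$K^2$ is not Radon. Consider the subspace $L=\{(z^-,z^+):z\in2^\om\}$, and
identify its underlying set with $2^\om$. By (\ref{local}), the sets
$W_z\cap V$ with $z\in V$ form a base at $z$ in $L$. These sets are
countable, so it is enough to find a Borel probability on $L$ which vanishes
on points. In Case B we have one by assumption.

In Case A, note that $w_k(z)\in W_z$, so $w_k(z)\to z$ in $L$. Let $\cI$ be
the $\sig$-ideal generated by the sets $\overline F\sm F$ with $F$ closed in
$L$. No Borel subset $B$ of $2^\om$ with $\lambda(B)>0$ belongs to $\cI$.
Indeed, let $F_j$, $j<\om$, be closed in $L$, and choose countable
$D_j\sq F_j$ with $\overline{D_j}=\overline{F_j}$. The point $z\in B$ given
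by item 3 of Lemma \ref{key} belongs to $F_j$ whenever it belongs to
$\overline{F_j}$. Thus $z\notin\bigcup_j(\overline{F_j}\sm F_j)$.

The sets $B\bigtriangleup N$, with $B$ Borel in $2^\om$ and $N\in\cI$, form
a $\sig$-algebra. By the preceding paragraph,
$B\bigtriangleup N\mapsto\lambda(B)$ is a well defined, countably additive
probability on it, and it vanishes on points. The $\sig$-algebra contains
the closed subsets of $L$, and therefore all Borel subsets of $L$.

\bigskip\noindent
$K$ is Radon. Suppose that $\mu$ is a nonzero locally null Borel measure on
a subspace $S\sq K$. Define a Borel measure on $2^\om$ by
$\nu(B)=\mu(S\cap B^*)$. It vanishes on points. Let $F$ be its closed
support, and let $F'$ be the set of points which are limits of $F$ both from
the left and from the right. Since $F\sm F'$ is countable, we may discard a
null Borel set and assume that $S\sq(F')^*$.

No point $z^-$ belongs to $S$. Otherwise $S\cap V^*\sm A_z$ would be null
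for some $V\ni z$. The open set $V\cap\{t:t<z\}$ would then be $\nu$-null
and so disjoint from $F$, contrary to $z\in F'$.

For each $z^+\in S$ fix a clopen $V_z\ni z$ with
$\mu(S\cap V_z^*\cap A_z)=0$. The open set $V_z\cap O_z$ is $\nu$-null, so
\begin{equation}\label{holes}
F\cap V_z\cap\{t:t>z\}\sq\bigcup_kH_k(z).
\end{equation}
The left side is nonempty, so $\rho(z)>0$. In Case B this is already a
contradiction. Assume from here on that we are in Case A.

We use (\ref{holes}) to recover $y_{\rho(z)}$ from $F$ and $z$. For
$z\in F'$ there are infinitely many $n$ such that $z(n)=0$ and $F$ meets
$[(z\res n)\cat1]$. List them as $m_1(z)<m_2(z)<\cdots$, and let $g_i(z)$ be
the least $u\in2^\om$ such that
$$(z\res m_i(z))\cat1\cat u\in F.$$
The value $g_i(z)$ depends only on $z\res(m_i(z)+1)$, so $g_i$ is continuous
on $F'$. Now let $z^+\in S$. By (\ref{holes}), for all large $i$ the point
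$(z\res m_i(z))\cat1\cat g_i(z)$ lies in some hole $H_k(z)$. Then
$$n_k(z)=m_i(z)\quad\mbox{ and }\quad g_i(z)\res k=y_{\rho(z)}\res k.$$
The first equation shows that $k\to\infty$ as $i\to\infty$. By the second,
$g_i(z)\to y_{\rho(z)}$.

Thus $z^+\mapsto y_{\rho(z)}$ is a Borel map from $S$ to $Y$. Applying item
1 of Lemma \ref{key} to the image of $\mu$, we obtain $\al$ for which the
Borel set
$$S_\al=\{z^+\in S:\rho(z)=\al\}$$
has positive measure.

This set is discrete. Suppose that $z^+,t^+\in S_\al$ are distinct and
$t^+\in V_z^*\cap A_z$. Since $\rho(t)=\rho(z)$, we have $t\notin W_z$. By
(\ref{local}) there is $V'\ni t$ with $(V')^*\sq V_z^*\cap A_z$. Then
$\nu(V')=0$, which is impossible because $t\in F$.

It follows that every subset of $S_\al$ is Borel in $S$. So
$E\mapsto\mu(S_\al\cap E^*)$ is a nonzero measure on all subsets of $2^\om$
which vanishes on points. Case A excludes this, and the proof of Theorem
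\ref{main} is complete.
\qed

\bigskip
One might now look for a space whose square is Radon and whose cube is not.
There is none. As in \cite{miller}, what matters is how close the complement
of the diagonal $\diag$ comes to being $F_\sig$. For compact $X$, let $P(X)$
be the compact space of Radon probabilities on $X$ with the weak$^*$
topology.

\begin{theorem}\label{square}
For any space $X$ the following are equivalent.
\begin{enumerate}
\item[(a)] $X^2$ is Radon.
\item[(b)] $X^\om$ is Radon.
\item[(c)] $T\times X$ is Radon for every Radon space $T$.
\end{enumerate}
If $X$ is compact, they are also equivalent to each of the following.
\begin{enumerate}
\item[(d)] $P(X)$ is Radon.
\item[(e)] For every Borel measure on $X^2$, the set $X^2\sm\diag$ is the
union of an $F_\sig$ set and a null set.
\end{enumerate}
\end{theorem}

The same tool answers a question recorded by Fremlin \cite[434Z]{fremlin}.

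\begin{theorem}\label{image}
A continuous image of a compact Radon space is Radon.
\end{theorem}

The tool is a lifting lemma for Borel measures which need not be regular.
Its proof uses the technique of regular extensions of Lembcke \cite{lem}
and Bachman and Sultan \cite{bs}. We apply it to a lattice containing the
preimages of all Borel sets as well as the closed sets.

\begin{lemma}\label{lift}
Let $f:M\to N$ be a continuous map between compact spaces, and let $\mu$ be
a Borel probability on $N$. Let $\cE$ be a nonempty family of closed subsets
of $M$, closed under finite intersections, with $\mu(f[E])=1$ for all
$E\in\cE$. Then there is a Borel probability $\theta$ on $M$ whose image
under $f$ is $\mu$, such that $\theta(E)=1$ for all $E\in\cE$.
\end{lemma}

\proof
Let $\cL$ consist of the finite unions of sets $F\cap f^{-1}[B]$ with $F$
closed in $M$ and $B$ Borel in $N$. It is closed under finite unions and
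intersections. Each member of $\cL$ has a Borel image and meets each fiber
of $f$ in a compact set. Let $\cA$ be the algebra generated by $\cL$.

The finitely additive probabilities on $\cA$ form a compact subset of
$[0,1]^{\cA}$. Among them there is a $\theta_0$ such that
\begin{equation}\label{cond}
\theta_0(f^{-1}[B])=\mu(B)\mbox{ for Borel }B,\qquad
\theta_0(E)=1\mbox{ for }E\in\cE.
\end{equation}
By compactness it suffices to satisfy these conditions for one $E\in\cE$ and
the pieces $B$ of one finite Borel partition of $N$. To do so, put mass
$\mu(B)$ at a point of $E\cap f^{-1}[B]$ for each piece of positive measure.

By the regular extension theorem, stated and proved in the appendix, there
is a finitely additive probability $\theta$ on $\cA$ with
$\theta\geq\theta_0$ on $\cL$ and
$$\theta(A)=\sup\{\theta(C):C\in\cL,\ C\sq A\}\quad\mbox{ for }A\in\cA.$$
The sets $E$, $f^{-1}[B]$ and $M\sm f^{-1}[B]$ belong to $\cL$, so $\theta$
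also satisfies (\ref{cond}).

Suppose that $A_n\in\cA$ decrease and $\theta(A_n)\geq\eps>0$. Choose
$C_n\in\cL$ inside $A_n$ with $\theta(A_n\sm C_n)<\eps2^{-n-2}$, and put
$C_n'=C_0\cap\cdots\cap C_n$. Then
$$\mu(f[C_n'])\geq\theta(C_n')\geq\eps/2,$$
so some point $y$ belongs to every $f[C_n']$. The sets $C_n'\cap f^{-1}(y)$
are compact, nonempty and decreasing. Hence $\bigcap_nA_n\neq\emptyset$.

So $\theta$ is countably additive on $\cA$. It extends to the $\sig$-algebra
generated by $\cA$, which is the Borel $\sig$-algebra of $M$.
\qed

\bigskip\noindent
Proof of Theorem \ref{image}\par\noindent
Let $f$ map the compact Radon space $M$ continuously onto $N$. By Lemma
\ref{lift} with $\cE=\{M\}$, any Borel probability $\mu$ on $N$ is the image
of a Borel probability $\theta$ on $M$. For Borel $B\sq N$, approximate
$f^{-1}[B]$ from inside in $\theta$-measure by compact sets. Their images
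approximate $B$ in $\mu$-measure.
\qed

\bigskip\noindent
Proof of Theorem \ref{square}\par\noindent
Suppose first that $X$ is compact. Closed subspaces of Radon spaces are
Radon, and $X^2$ embeds in $X^\om$. It also embeds in $P(X)$, by
$(x,x')\mapsto\frac13\delta_x+\frac23\delta_{x'}$. So each of (b) and (d)
implies (a). To get (a) from (c), take $T$ to be first a point and then $X$.
Clearly (a) implies (e).

Call a Borel probability on $X^2$ \emph{nearly diagonal} if, for each
continuous $h:X\to{\mathbb R}$, we have $h(x)=h(x')$ for almost all
$(x,x')$. Consider the property
\begin{quote}
$(*)$ every nearly diagonal probability on $X^2$ gives $\diag$ measure one.
\end{quote}
A closed subset of $X^2$ disjoint from $\diag$ is covered by finitely many
sets $\{(x,x'):h(x)\neq h(x')\}$. Hence (e) implies $(*)$. We derive (c),
(b) and (d) from $(*)$. Below, $h$ ranges over continuous maps from $X$ into
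the spaces ${\mathbb R}^n$.

\medskip\noindent
$(*)$ implies (c). Any Borel measure on $T\times X$ has a Radon marginal on
$T$, so it is enough to treat compact $T$. Suppose that $T\times X$ is not
Radon. Proposition \ref{crit} gives a locally null probability on a
subspace, which we regard as a Borel probability $\mu$ on $T\times X$. Let
$C$ be the complement of the union of the $\mu$-null open sets. Then
$\mu(C)=0$, and every compact set disjoint from $C$ is null.

Let $f:T\times X^2\to T\times X$ omit the last coordinate, and put
$$E_h=\{(t,x,x'):(t,x')\in C,\ h(x)=h(x')\}.$$
These closed sets form a family closed under finite intersections. We check
that $\mu(f[E_h])=1$. For a closed rational box $J\sq{\mathbb R}^n$, let
$$U_J=\{t\in T:(\{t\}\times h^{-1}[J])\cap C=\emptyset\}.$$
This set is open, and $D\times h^{-1}[J]$ is null for every compact
$D\sq U_J$. Since the marginal of $\mu$ on $T$ is Radon,
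$U_J\times h^{-1}[J]$ is null. If $(t,x)\notin f[E_h]$, then $h(x)$ is
outside the compact set $\{h(x'):(t,x')\in C\}$. So $(t,x)$ belongs to one
of the countably many null sets $U_J\times h^{-1}[J]$, as required.

Lemma \ref{lift} gives a lifting $\theta$ of $\mu$ with $\theta(E_h)=1$ for
all $h$. Its marginal on $X^2$ is nearly diagonal. By $(*)$, for
$\theta$-almost all $(t,x,x')$ we have $x=x'$, and hence $(t,x)\in C$. This
contradicts $\mu(C)=0$.

In particular, every compact space with $(*)$ is Radon.

\medskip\noindent
$(*)$ implies (b). The image of a nearly diagonal probability on
$(X^\om)^2$ under $(x,x')\mapsto(x_i,x_i')$ is nearly diagonal. So
$x_i=x_i'$ almost everywhere for each $i$, and $x=x'$ almost everywhere.
Thus $X^\om$ has $(*)$ and is Radon.

\medskip\noindent
$(*)$ implies (d). We show that $P(X)$ has $(*)$. Let $\mu$ be a nearly
diagonal probability on $P(X)^2$. Let $f:P(X^2)\to P(X)^2$ send a measure to
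its pair of marginals, and this time put
$$E_h=\{\gamma\in P(X^2):\gamma(\{(x,x'):h(x)=h(x')\})=1\}.$$
Again these sets are closed and form a family closed under finite
intersections.

If $p,q\in P(X)$ have the same image under $h$, then $(p,q)\in f[E_h]$. To
see this, partition $h[X]$ into finitely many Borel sets of diameter at most
$\eps$, and let $X_i$ be their preimages. Using Radon products, form
$$\gamma_\eps=\sum_{p(X_i)>0}\frac{(p\res X_i)\otimes(q\res X_i)}{p(X_i)}.$$
This measure has marginals $p,q$ and is carried by the closed set where
$|h(x)-h(x')|\leq\eps$. Any cluster point as $\eps\to0$ belongs to $E_h$ and
has the same marginals. Equality of the images of $p$ and $q$ under $h$ is
tested by the integrals of countably many continuous functions. As $\mu$ is
nearly diagonal, it follows that $\mu(f[E_h])=1$.

Take $\theta$ from Lemma \ref{lift}. The map $\gamma\mapsto\gamma(B)$ is
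lower semicontinuous for open $B\sq X^2$. By Dynkin's lemma it is Borel for
every Borel $B$. Therefore
$$B\mapsto\int\gamma(B)\,d\theta(\gamma)$$
is a Borel probability on $X^2$. It is nearly diagonal because
$\theta(E_h)=1$ for all $h$. By $(*)$, $\theta$-almost every $\gamma$ is
carried by $\diag$, and so has equal marginals. Hence $\mu$ is carried by
the diagonal of $P(X)^2$.

\medskip
Now let $X$ be arbitrary. As before, each of (b) and (c) implies (a). Assume
(a). Then $X$ is Radon, being homeomorphic to the closed set $\diag$, and
every compact subset of $X$ has $(*)$. Let $\mu$ be a Borel measure on
$X^\om$ and let $\eps>0$. Its marginals are Radon, so there are compact
$X_i\sq X$ such that the complement of $\prod_iX_i$ has measure less than
$\eps$. The argument for (b) above shows that $\prod_iX_i$ has $(*)$, so it
is Radon. As $\eps$ was arbitrary, $\mu$ is inner regular with respect to
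compact sets. This gives (b). For (c), use in the same way a set
$T\times X_0$ with $X_0$ compact.
\qed

\bigskip
Remark. By Theorem \ref{square}, the space $K$ of Theorem \ref{main} is also
a ZFC example of a compact Radon space for which $P(K)$ is not Radon. The
same theorem shows that whenever the product of two Radon spaces fails to
be Radon, the square of each factor fails as well.

\begin{question}
Is there in ZFC a perfectly normal compact space whose square is not Radon?
\end{question}

\newpage

\begin{center}
Appendix
\end{center}

Here are proofs of the two known facts used above.

\begin{quote}
A compact space $X$ is Radon iff none of its subspaces carries a nonzero
locally null Borel measure. (Proposition \ref{crit})
\end{quote}

\proof
Suppose that $S\sq X$ carries such a measure $\mu$, and put
$\mu'(B)=\mu(B\cap S)$ for Borel $B\sq X$. The union of the $\mu'$-null open
sets contains $S$, so it has positive measure. All its compact subsets are
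null. Hence $X$ is not Radon.

Conversely, suppose that no subspace carries such a measure. Let $\mu$ be a
Borel measure on $X$ and let $U$ be open. Choose a $\sig$-compact $E\sq U$
of the largest possible measure. Then $\mu(C\sm E)=0$ for every compact
$C\sq U$. As $U$ is locally compact, the restriction of $\mu$ to $U\sm E$ is
locally null, and so it is zero. Thus open sets can be approximated from
inside by compact sets. The Borel sets which, together with their
complements, can be so approximated form a $\sig$-algebra. It contains the
open sets, and therefore all Borel sets.
\qed

\bigskip
\begin{quote}
Let $\cL$ be a lattice of subsets of $M$ containing $\emptyset$ and $M$. Let
$\theta_0$ be a finitely additive probability on the algebra $\cA$ generated
by $\cL$. Then there is a finitely additive probability $\theta$ on $\cA$
such that $\theta\geq\theta_0$ on $\cL$ and
$\theta(A)=\sup\{\theta(C):C\in\cL,\ C\sq A\}$ for all $A\in\cA$.
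(Regular extension; compare \cite{lem,bs}.)
\end{quote}

\proof
Order the finitely additive probabilities on $\cA$ by comparing their values
on $\cL$. By compactness every chain has an upper bound, so there is a
maximal $\theta\geq\theta_0$. Fix $C\in\cL$ and put
$$c=\sup\{\theta(D):D\in\cL,\ D\cap C=\emptyset\}.$$

Let $\cL_0$ be a finite sublattice containing $\emptyset$ and $M$. For each
atom $a$ of the algebra it generates, let $\hat a$ be the least member of
$\cL_0$ containing $a$. Place mass $\theta(a)$ at a point of $\hat a$,
choosing the point in $C$ if possible. The resulting probability is at least
$\theta$ on $\cL_0$. The union of those $\hat a$ which miss $C$ is a member
of $\cL$ disjoint from $C$. So the total mass placed outside $C$ is at most
$c$.

A cluster point of these probabilities, as $\cL_0$ increases, is some
$\theta'\geq\theta$ with $\theta'(C)\geq1-c$. By maximality
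$\theta(M\sm C)\leq c$. So the required formula holds for complements of
members of $\cL$. Every member of $\cA$ is a finite union of differences of
members of $\cL$, so the formula holds throughout $\cA$.
\qed

\end{document}
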